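\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wt}{\widetilde}

\title[Spanning forests and the harmonic model]{An Explicit Isomorphism between the Uniform Spanning Forest and the Harmonic Model}
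\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The uniform spanning forest of $\Z^d$ has the same entropy as the \emph{harmonic model}, the compact group of harmonic functions with values in $\R/\Z$. This coincidence goes back to Burton and Pemantle, and it raised the problem of finding a direct correspondence between the two systems.

We construct one for every $d\ge2$. Orient the lattice from the forest by the Backman--Baker--Yuen rule, project the orientation onto gradients, and reduce modulo $1$. For $d\le 4$ this is an equivariant isomorphism from the uniform spanning tree to the harmonic model modulo constants. For $d\ge5$ the same holds once the trees are given a random cyclic order. We also show that the covering map of Schmidt and Verbitskiy, which starts from sandpiles, is not almost one-to-one.
\end{abstract}

\maketitle

\section{Introduction}

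A finite connected graph has as many spanning trees as it has harmonic functions with values in $\TT=\R/\Z$, counted modulo constants. This is one reading of the matrix-tree theorem, since these functions form a copy of the \emph{sandpile group}. Many bijections explain the equality, and they make the set of spanning trees a torsor for the group. This paper is about what remains of that picture on $\Z^d$, for $d\ge 2$.

On the lattice, the random spanning tree becomes the \emph{uniform spanning forest} of Pemantle \cite{Pe}. The group becomes the \emph{harmonic model}
\[
X:=\Big\{\varphi\in\TT^{\Z^d}: 2d\,\varphi(x)=\sum_{|y-x|=1}\varphi(y)\text{ for all }x\Big\},
\]
with its Haar measure. Translations act on both. Burton and Pemantle \cite{BP} computed the entropy of the first system, and Lind, Schmidt and Ward \cite{LSW} computed that of the second. Both answers are
\[
\mathsf h_d=\int_{[0,1]^d}\log\Big(2d-2\sum_{i=1}^d\cos 2\pi t_i\Big)\,dt .
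\]
The coincidence raised the problem of relating the two systems directly; see \cite[Section 1.1]{SV} for its history. Both systems are Bernoulli \cite{RS,LT}, so Ornstein theory provides an abstract isomorphism. That isomorphism is deduced from the equality of entropies and therefore does not explain it. It also ignores the group structure of $X$.

There have been several partial answers. Solomyak \cite{So} mapped the spanning trees of finite regions to well-separated points of $X$, which gives a direct proof that the entropies agree. Bowen and Li \cite{BL} extended the entropy identity to residually finite groups. The closest earlier work is that of Schmidt and Verbitskiy \cite{SV}. They used recurrent sandpiles in place of forests, and built an equivariant, entropy-preserving map onto $X$. They left open whether it is almost one-to-one, and obtained an isomorphism only for the dissipative version of the model. They also pointed out an obstacle to working with trees: the bijections between sandpiles and trees in finite regions do not fit together as the region grows.

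We get around this obstacle with the bijection of Backman, Baker and Yuen \cite{BBY} (the \emph{BBY bijection}), which sends spanning trees to orientations. Ding, McDonough, T\'othm\'er\'esz and Yuen \cite{DMTY} proved that the resulting torsor is \emph{consistent} under deletion and contraction. Their proof rests on three ideas. A generator of the sandpile group acts by a short and explicit list of reversals. The bijection restricts to minors. Finally, two trees can be compared by pairing a circuit with a cocircuit whose signs both trees constrain, a device that originates in \cite{Di}. We turn the first two ideas into probability estimates that do not depend on the size of the graph. These estimates allow us to run the third in infinite volume, where it shows that two forests with the same image are equal.

\subsection{Statement of the Main Theorems}

A \emph{1-chain} is a real function on directed edges that changes sign when an edge is reversed. An \emph{orientation} is a 1-chain with values $\pm1$. The gradient of a function is $\nabla u(x,y)=u(y)-u(x)$, and its Laplacian is $\Delta u(x)=\sum_{|y-x|=1}(u(x)-u(y))$. We identify the harmonic model modulo constants with the compact group
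\[
X_0:=\{\nabla\varphi:\varphi\in X\}.
\]

A \emph{signature} $\sigma$ chooses one of the two directions of every finite circuit. It is \emph{acyclic} if every finite set of edges carries a 1-chain whose sum is positive along all the chosen circuits in that set.

\begin{ex}
On $\Z^2$, direct every circuit counterclockwise. On any $\Z^d$, order the edges lexicographically by their midpoints, and direct every circuit so that its least edge points in a positive coordinate direction. Both signatures are acyclic and translation invariant.
\end{ex}

Let $T$ be the uniform spanning forest. Each of its trees has one end. There is one tree if $d\le4$, and there are infinitely many if $d\ge5$. Give the trees independent uniform labels in $[0,1)$, let $\tau(x)$ be the label of the tree of $x$, and put $\omega=(T,\tau)$. Define an orientation $\OO=\OO_\sigma(\omega)$ by three rules.
\begin{itemize}
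\item An edge of $T$ points away from the end of its tree.
\item Any other edge with both endpoints in one tree closes a circuit with $T$, and it follows the direction that $\sigma$ gives to this circuit.
\item An edge between two trees points from the smaller label to the larger.
\end{itemize}
We write $\bar\omega=(T,\nabla\tau\bmod 1)$ for the forest with its labels taken up to rotation. If $d\le 4$, then $\bar\omega$ is just the uniform spanning tree. If $d\ge5$, it amounts to the forest with a uniformly random cyclic order on its trees.

\begin{thmx}\label{thm:main}
Let $d\ge2$, and let $\sigma$ be a translation-invariant acyclic signature of $\Z^d$.
\begin{enumerate}
\item The limit
\[
Y:=\lim_{\eps\downarrow0}\nabla(\Delta+\eps)^{-1}\big(\operatorname{indeg}_{\OO}-d\big)
\]
exists in $L^2$ at every edge. Its reduction $\Phi:=Y\bmod1$ lies in $X_0$ and depends only on $\bar\omega$.
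\item The map $\bar\omega\mapsto\Phi$ commutes with translations, sends the law of $\bar\omega$ to the Haar measure of $X_0$, and has an almost everywhere defined measurable inverse.
\item Under $\Phi$, the BBY torsors of wired boxes converge to translations of $X_0$. The generator of the sandpile group attached to a vertex $v$ becomes subtraction of the unit current from infinity to $v$.
\end{enumerate}
\end{thmx}

The precise form of (3) is \eqref{eq:torsor} below.

\begin{remark}
The constants have to be divided out. An equivariant lift of $\bar\omega\mapsto\Phi$ to $X$ would give an equivariant section $s:X_0\to X$. Then $\varphi-s(\nabla\varphi)$ would be a nonconstant invariant function of $\varphi\in X$, although $X$ is ergodic.
\end{remark}

Our second theorem answers the question left open in \cite{SV}. We recall the definitions in Section~\ref{sec:further}.

\begin{thmx}\label{thm:SV}
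For every $d\ge2$ and every measure of maximal entropy on the recurrent sandpiles of $\Z^d$, the conditional measures on the fibres of the Schmidt--Verbitskiy map are almost surely nonatomic. In particular, this map is not almost one-to-one.
\end{thmx}

Some further ingredients come from earlier work. Coding an algebraic action by convolution with a Green function is the homoclinic method of \cite{ES,SV}, and Hayes \cite{Ha} used such convolutions with kernels that are not summable. We recognize Haar measure through invariance under homoclinic translations, as Lind and Schmidt do in \cite{LS}. A random order on the trees for $d\ge5$ appears in the work of J\'arai and Redig on sandpiles \cite{JR}.

\subsection{Organization and Conventions}

Section~\ref{sec:background} collects the known results that we use. Section~\ref{sec:finite} proves two estimates for finite graphs, and Section~\ref{sec:limit} turns them into couplings on $\Z^d$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:further} contains the proof of Theorem~\ref{thm:SV} and some questions.

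Statements about random objects hold almost surely. Decorations pass to derived objects; for example, $T'$, $\OO'$ and $Y'$ are built from $\omega'$.

\section{Background and Notation}\label{sec:background}

\subsection{Chains, Flows and Gradients}

The product $ab$ of two 1-chains is a function on undirected edges. We write $\ip ab$ for its sum when it has finite support. We call $a$ \emph{compatible} with an orientation $\OO$, and write $a\sim\OO$, if $a\OO\ge0$ everywhere. Directed edges, paths and circuits are viewed as 1-chains with values in $\{0,\pm1\}$.

Let $\nabla^*a(x)$ be the sum of $a$ over the edges at $x$, each directed towards $x$. Thus $\Delta=\nabla^*\nabla$. A \emph{flow} is a 1-chain $a$ with $\nabla^*a=0$; its support may be infinite. Summation by parts gives
\begin{equation}\label{eq:orth}
\ip{\nabla u}{a}=0\qquad\text{if $a$ is a flow and $u$ has finite support.}
\end{equation}
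For a vertex set $A$, the chain $\nabla\one_A$ is the edge boundary $\partial A$ directed into $A$. By \eqref{eq:orth}, if $A$ is finite and $\nabla\one_A\sim\OO$, then every flow compatible with $\OO$ or with $-\OO$ vanishes on $\partial A$.

\subsection{The Backman--Baker--Yuen Bijection}

Let $G$ be a finite connected multigraph with a root and an acyclic signature $\sigma$. We regard $\sigma$ as a set of directed circuits. A 1-chain $w$ \emph{induces} $\sigma$ if $\ip wC>0$ for all $C\in\sigma$.

Given a spanning tree $T$, let $\rho_x$ be the path in $T$ from the root to $x$. For an edge $f$, let $D_f$ be the set of vertices $x$ such that $\rho_x$ uses $f$. A directed edge $e=(x,y)$ outside $T$ has the \emph{fundamental circuit}
\begin{equation}\label{eq:fund}
C_e=e+\rho_x-\rho_y .
\end{equation}
The orientation $\beta_\sigma(T)$ directs $T$ away from the root, and directs every other edge $e$ so that $C_e\in\sigma$.

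Two orientations are in the same \emph{class} if they are related by reversals of directed circuits and directed cuts. An orientation is \emph{minimal} if all its directed circuits lie in $\sigma$ and every vertex can be reached from the root by a directed path. The facts below are the special case of the cited results in which every cocircuit (minimal cut) is directed away from the root.

\begin{thm}[{\cite{BBY}; \cite[Section 2 and Lemma 4.1]{DMTY}}]\label{thm:BBY}\hfill
\begin{enumerate}
\item The map $\beta_\sigma$ is a bijection from spanning trees to minimal orientations. Every class contains exactly one minimal orientation.
\item The minimal orientation in the class of $\OO$ arises from $\OO$ by reversing pairwise disjoint directed circuits and cocircuits.
\item The sandpile group acts simply transitively on the classes. If $a\sim\OO$ has values in $\{0,\pm1\}$, then the group element $[-a]$ sends the class of $\OO$ to that of $\OO-2a$. Adding an integer flow to $a$ does not change this element.
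\item If an edge of $T$ is contracted, or an edge outside $T$ is deleted, then the BBY orientation of the resulting tree is the restriction of $\beta_\sigma(T)$. Here the circuits and cocircuits of the minor inherit their directions from $G$ by restriction.
\end{enumerate}
\end{thm}

The \emph{BBY torsor} is the action on spanning trees given by (1) and (3).

\subsection{The Uniform Spanning Forest}

Let $G_n$ be obtained from $\Z^d$ by identifying all vertices outside $[-n,n]^d$ to a root and removing the loops. Let $T_n$ be a uniform spanning tree of $G_n$.

\begin{thm}[\cite{Pe,BLPS}]\label{thm:USF}
Let $d\ge 2$. The trees $T_n$ converge in law to a translation-invariant spanning forest $T$. All trees of $T$ are infinite and have one end. There is one tree if $d\le4$, and there are infinitely many otherwise. For every set $B$ of edges of $G_n$,
\begin{equation}\label{eq:mono}
\PP(B\subseteq T_n)\le\PP(B\subseteq T).
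\end{equation}
\end{thm}

For this forest, $\rho_x$ denotes the infinite path of $T$ that ends at $x$, so that $\nabla^*\rho_x=\one_x$. The sets $D_f$ are defined as before, and they are finite because the trees have one end. An edge of $\Z^d$ is \emph{inner} if its endpoints lie in one tree, and \emph{outer} otherwise. For an inner edge outside $T$, formula \eqref{eq:fund} gives a finite circuit. We write $\mu$ for the law of $\omega=(T,\tau)$.

\subsection{Projection onto Gradients}

On $\Z^d$, the operator $\eps(\Delta+\eps)^{-1}$ is convolution with the law $p_\eps$ of a simple random walk stopped at an independent geometric time. This law has exponential tails, and $p_\eps(x)\to0$ for each $x$ as $\eps\to0$. For a bounded 1-chain $a$, set
\[
\Pi_\eps a:=\nabla(\Delta+\eps)^{-1}\nabla^*a .
\]

\begin{lemma}\label{lem:proj}
Let $a$ be a bounded random 1-chain, defined equivariantly on a probability space with a measure-preserving action of $\Z^d$. Then $\Pi_\eps a$ converges in $L^2$ at every edge to a gradient $\Pi a$, and $a-\Pi a$ is a flow. Moreover,
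\[
\EE\sum_{i=1}^d\big((\Pi a)(a-\Pi a)\big)(0,\mathbf e_i)=0,
\]
where $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis. If $a=\nabla u$ with $u$ bounded and equivariant, then $\Pi a=a$.
\end{lemma}

\begin{proof}
Equivariant square-integrable functions and 1-chains form the Hilbert spaces $L^2$ and $(L^2)^d$. Between them $\nabla$ is bounded, with adjoint $\nabla^*$. By the spectral theorem, $\Pi_\eps=\nabla\nabla^*(\nabla\nabla^*+\eps)^{-1}$ converges strongly to the orthogonal projection onto the closure of the range of $\nabla$. The kernel of this projection is $\ker\nabla^*$. A limit of gradients sums to zero around every circuit, so it is the gradient of some function, which need not be equivariant.
\end{proof}

\section{Two Estimates for the BBY Bijection}\label{sec:finite}

In this section $G$ is a finite connected rooted graph and $T$ is a uniform spanning tree. We perturb $T$ in two ways. In each case we bound the probability that a given circuit or cut is involved by the probability that it is fundamental for $T$.

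\subsection{Changing the Signature}

Let $\sigma$ and $\wt\sigma$ be acyclic signatures. Define $\wt T$ by requiring that $\OO=\beta_\sigma(T)$ and $\wt\OO=\beta_{\wt\sigma}(\wt T)$ lie in the same class. The map $T\mapsto\wt T$ is a permutation, so $\wt T$ is uniform. Acyclic signatures are the chambers of a hyperplane arrangement, as in \cite{Yu}, and we first cross a single wall.

\begin{lemma}\label{lem:wall}
Suppose that $\sigma$ and $\wt\sigma$ differ on a single circuit $C$. Then $\OO-\wt\OO$ is a multiple of $C$. If $T\ne\wt T$, then each of the two trees contains all but one edge of $C$, and $T\setminus C=\wt T\setminus C$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:BBY}(2), we obtain $\wt\OO$ from $\OO$ by reversing disjoint circuits and cocircuits. A reversed cocircuit would point towards the root in one of the two orientations, which is impossible. A reversed circuit lies in $\sigma$ while its negative lies in $\wt\sigma$, so it is $C$. This proves the first claim.

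If $C$ is not a fundamental circuit of $T$, then $\beta_{\wt\sigma}(T)=\beta_\sigma(T)$, and hence $\wt T=T$. The same applies to $\wt T$. We may therefore assume that $C$ is fundamental for both trees. For either tree, contract its edges in $C$ and delete the remaining edge of $C$, which has become a loop. The result is $G/C$ in both cases.

We claim that $\sigma$ and $\wt\sigma$ give $G/C$ the same signature. Take chains inducing $\sigma$ and $\wt\sigma$. The segment between them contains a chain $w_0$ with $\ip{w_0}C=0$, and $w_0$ induces the common direction of every other circuit. Two lifts to $G$ of a directed circuit of $G/C$ differ by a flow supported on $C$, that is, by a multiple of $C$. They have the same pairing with $w_0$, and the claim follows. The cocircuits of $G/C$ are directed away from the root in both cases.

By Theorem~\ref{thm:BBY}(4), the BBY orientations of $T\setminus C$ and $\wt T\setminus C$ in $G/C$ are the restrictions of $\OO$ and $\wt\OO$. These restrictions are equal, so $T\setminus C=\wt T\setminus C$.
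\end{proof}

\begin{prop}\label{prop:signature}
Let $\mathcal C$ be the set of circuits on which $\sigma$ and $\wt\sigma$ differ. Then $\OO-\wt\OO$ is a flow, and $\wt T$ arises from $T$ by successive exchanges along fundamental circuits that belong to $\mathcal C$. For every edge $f$,
\[
\PP(f\in T\triangle\wt T)\le2\sum_{C\in\mathcal C,\ f\in C}\PP(C\setminus f\subseteq T).
\]
\end{prop}

\begin{proof}
Let $w$ and $\wt w$ induce the two signatures, and move along the segment from $w$ to $\wt w$. Each circuit in $\mathcal C$ changes direction once, and no other circuit does. Distinct circuits $C,C'\in\mathcal C$ change simultaneously only if $\ip wC\ip{\wt w}{C'}=\ip w{C'}\ip{\wt w}C$. This is a nontrivial linear condition on $w$, so a small perturbation of $w$ excludes it.

Now apply Lemma~\ref{lem:wall} at each change. If $f$ enters or leaves the tree when $C$ changes direction, then $f\in C$, and either the tree before or the tree after contains $C\setminus f$. Both trees are uniform, so the estimate follows from a union bound.
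\end{proof}

\subsection{The Action of a Generator}

Fix $\sigma$ and a vertex $v$ other than the root. Let $\OO^v=\beta_\sigma(T^v)$ be the minimal orientation in the class of $\OO-2\rho_v$. Any two paths from the root to $v$ differ by a flow. Hence $T\mapsto T^v$ is the BBY action of a fixed element of the sandpile group, the \emph{generator attached to $v$}. In particular, $T^v$ is uniform.

The next result plays the role of the description of the action of an arc in \cite[Theorem 4.6]{DMTY}. The sets in it are analogous to the waves of a sandpile avalanche \cite{IKP}.

\begin{prop}\label{prop:generator}
There is a nested family $\cA$ of connected vertex sets, each containing $v$ but not the root, such that
\begin{equation}\label{eq:generator}
\OO^v=\OO-2\rho_v+2\kappa,\qquad\text{where }\kappa=\sum_{A\in\cA}\nabla\one_A .
\end{equation}
The boundaries of these sets are pairwise disjoint, and $\nabla\one_A\sim\OO^v$ for all $A\in\cA$. For every vertex set $A$ and every $f\in\partial A$,
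\begin{equation}\label{eq:cutbound}
\PP(A\in\cA)\le\PP(D_f=A).
\end{equation}
\end{prop}

\begin{proof}
Put $\OO_1=\OO-2\rho_v$. This orientation directs $T$ away from $v$. Let $k(x)$ be the least number of edges traversed against $\OO_1$ by a path from the root to $x$. Let $\cA$ consist of the nonempty sets $A_i=\{k\ge i\}$ with $i\ge1$.

If $\OO_1$ directs an edge from $x$ to $y$, then $k(y)\le k(x)\le k(y)+1$. Thus the cuts $\partial A_i$ are pairwise disjoint, and $\partial A_i$ points out of $A_i$. Reversing all of them gives the orientation $\OO_2=\OO_1+2\nabla k$. A path that attains $k(x)$ is directed in $\OO_2$, so every vertex can be reached from the root. A directed circuit of $\OO_2$ avoids the reversed cuts, so it agrees with $\OO$ outside $T$. It is therefore a sum of fundamental circuits in $\sigma$, and it lies in $\sigma$ by acyclicity. Hence $\OO_2=\OO^v$, which is \eqref{eq:generator}.

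Let $A=A_i$. In $\OO_1$ every vertex can be reached from $v$, and no edge enters $A$. So $A$ is connected and contains $v$, and the restriction of $\OO_1$ to $G[A]$ is minimal for the root $v$. Similarly, no edge leaves $A$ in $\OO^v$, so the restriction of $\OO^v$ to $G-A$ is minimal for the original root.

Combine these two restrictions, and direct $\partial A$ out of $A$. The result is $\OO_1+2\nabla\min(k,i-1)$, which lies in the class of $\OO^v$. The two restrictions therefore determine $T^v$, and with it $T$. By Theorem~\ref{thm:BBY}(1), the number of trees with $A\in\cA$ is at most the number of pairs of spanning trees of $G[A]$ and $G-A$. Adding $f$ to such a pair gives a spanning tree of $G$ with $D_f=A$. This proves \eqref{eq:cutbound}.
\end{proof}

\section{Passing to Infinite Volume}\label{sec:limit}

Let $\sigma$ be an acyclic signature of $\Z^d$, not necessarily invariant. Give the edges at the root of $G_n$ independent uniform labels in $[0,1)$, independently of $T_n$. Define a signature $\sigma_n$ of $G_n$ as follows. A circuit that avoids the root is directed by $\sigma$. A circuit through the root leaves along the smaller label and returns along the larger.

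This signature is acyclic. To induce it, start from a chain that induces $\sigma$ in the box. On each edge directed into the root, add its label times a large constant.

Let $\tau_n(x)$ be the label of the first edge on the path of $T_n$ from the root to $x$. Put $\omega_n=(T_n,\tau_n)$ and $\OO_n=\beta_{\sigma_n}(T_n)$. An edge between two components of $T_n$ minus the root then points from the smaller label to the larger.

\begin{lemma}\label{lem:limit}
The data $\omega_n$, $\OO_n$, $(\rho_{n,x})_x$ and $(D_{n,f})_f$ converge jointly in law to $\omega$, $\OO_\sigma(\omega)$, $(\rho_x)_x$ and $(D_f)_f$. The topology is the product topology, with each $D_f$ in the discrete space of finite sets.
\end{lemma}

\begin{proof}
Couple the trees so that $T_n\to T$. If $f\notin T$, then $D_{n,f}=D_f=\emptyset$ for large $n$. If $f\in T$, then $D_f$ is a finite component of $T\setminus f$, so again $D_{n,f}=D_f$ for large $n$. In particular, $\rho_{n,x}\to\rho_x$.

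If $x$ and $y$ are joined in $T$, then the same path joins them in $T_n$ for large $n$. Conversely, sum \eqref{eq:mono} over the paths from $x$ to $y$ in the box. The probability that $T_n$ joins $x$ to $y$ without using the root is then at most the probability that $T$ joins them. So the indicators of these two events agree with probability tending to $1$. Given $T_n$, distinct components of $T_n$ minus the root carry independent uniform labels. The convergence of the labels, and then of the orientations, follows.
\end{proof}

Each estimate of Section~\ref{sec:finite} now yields a coupling. In both proofs we first condition on the labels at the root. The perturbed tree is then still uniform, so the perturbed labelled tree has the law of $\omega_n$.

For a finite edge set $S$ and an edge $f$, let
\[
\delta_f(S):=\PP\big(f\text{ is inner},\ f\notin T,\ C_f\not\subseteq S\big).
\]
This tends to $0$ as $S$ increases to the whole lattice.

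\begin{prop}\label{prop:couple1}
Let $\wt\sigma$ be an acyclic signature that agrees with $\sigma$ on all circuits contained in $S$. There is a coupling $(\omega,\wt\omega)$ of $\mu$ with itself such that $\wt\tau=\tau$, the chain $\OO_\sigma(\omega)-\OO_{\wt\sigma}(\wt\omega)$ is a flow, and $\PP(f\in T\triangle\wt T)\le2\delta_f(S)$ for all $f$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:signature} to $\sigma_n$ and $\wt\sigma_n$. They differ only on circuits that avoid the root and are not contained in $S$. An exchange along such a circuit preserves the tree edges at the root and the vertex sets of the components of the tree minus the root. Hence $\wt\tau_n=\tau_n$. By \eqref{eq:mono}, the sum in Proposition~\ref{prop:signature} is at most $\delta_f(S)$. Take a subsequential limit in law, and use Lemma~\ref{lem:limit} for each marginal.
\end{proof}

\begin{prop}\label{prop:couple2}
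Let $v\in\Z^d$, and let $(\omega,\omega^v)$ be any subsequential limit in law of $(\omega_n,\omega_n^v)$. This is a coupling of $\mu$ with itself. It can be realized together with a family $\cA$ of finite sets such that the following hold.
\begin{enumerate}
\item The sets in $\cA$ have pairwise disjoint boundaries, $\nabla\one_A\sim\OO^v$ for all $A\in\cA$, and \eqref{eq:generator} holds.
\item For every edge $f$, we have $\EE|\kappa(f)|\le\PP(v\in D_f)$.
\item If $d\ge3$, then $\cA$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Regard the family $\cA_n$ of Proposition~\ref{prop:generator} as a $\{0,1\}$-valued function on the finite connected sets that contain $v$. Pass to a further subsequence along which it converges jointly with the other data. By \eqref{eq:cutbound},
\[
\PP\big(f\in\partial A\text{ for some }A\in\cA_n\text{ with }|A|>M\big)\le\PP(|D_{n,f}|>M).
\]
By Lemma~\ref{lem:limit}, the right side tends to $0$ as $M\to\infty$, uniformly in $n$. Only finitely many connected sets of size at most $M$ contain $v$. Hence \eqref{eq:generator} passes to the limit. The other assertions of (1) are closed conditions. For (2), sum \eqref{eq:cutbound} over the sets $A$ with $v\in A$ and $f\in\partial A$, and let $n\to\infty$.

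For (3), let $k_n=\sum_{A\in\cA_n}\one_A$. Taking expectations in \eqref{eq:generator} gives $\nabla\EE k_n=\EE\rho_{n,v}$. So $\EE k_n$ vanishes at the root and satisfies $\Delta\EE k_n=\one_v$ in the box, as in Dhar's formula \cite{Dh}. Thus $\EE|\cA_n|=\EE k_n(v)$ is a diagonal value of the Green function of the box. It is bounded in $n$ when $d\ge3$, and Fatou's lemma gives $\EE|\cA|<\infty$.
\end{proof}

\section{A Proof of the Isomorphism}\label{sec:main}

From now on $\sigma$ is translation invariant. Since $\nabla^*\OO/2=\operatorname{indeg}_\OO-d$, Lemma~\ref{lem:proj} shows that $Y=\Pi(\OO/2)$ exists and is equivariant. It is a gradient $\nabla u$ with $\Delta u=\operatorname{indeg}_\OO-d$. The right side is integer valued, so $\Phi\in X_0$.

For $\theta\in[0,1)$, let $R_\theta$ subtract $\theta$ from all labels modulo $1$. This preserves $\mu$, and it reverses exactly the edges between $\{\tau<\theta\}$ and $\{\tau\ge\theta\}$. By Lemma~\ref{lem:proj},
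\begin{equation}\label{eq:rotate}
\OO(R_\theta\omega)=\OO-2\nabla\one_{\{\tau\ge\theta\}},\qquad
Y(R_\theta\omega)=Y-\nabla\one_{\{\tau\ge\theta\}} .
\end{equation}
So $\Phi\circ R_\theta=\Phi$ for every $\theta$. By Fubini's theorem, $\Phi$ agrees almost everywhere with a function of $\bar\omega$. This proves Theorem~\ref{thm:main}(1). We next identify the law of $\Phi$, and then turn to injectivity, which takes most of the work.

\subsection{The Image Measure}

Let $j_v:=\EE\rho_v$, the unit current from infinity to $v$. Since $D_f$ is finite,
\begin{equation}\label{eq:decay}
|j_v(f)|\le\PP(v\in D_f)\longrightarrow0\qquad\text{as }v\to\infty .
\end{equation}

\begin{lemma}\label{lem:shift}
We have $\nabla(\Delta+\eps)^{-1}\one_v\to j_v$ at every edge. In the coupling of Proposition~\ref{prop:couple2},
\begin{equation}\label{eq:shift}
Y^v=Y-j_v+\kappa .
\end{equation}
In particular, $\Phi(\omega^v)=\Phi(\omega)-j_v \pmod 1$.
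\end{lemma}

\begin{proof}
The chain $\kappa$ is the gradient of a Lipschitz function $k$. Hence
\[
\Pi_\eps\kappa=\nabla(k-p_\eps*k)=\kappa-p_\eps*\kappa .
\]
By Proposition~\ref{prop:couple2}(2) and translation invariance,
\[
\EE|(p_\eps*\kappa)(f)|\le\sum_xp_\eps(x)\,\PP(v+x\in D_f),
\]
which tends to $0$ by \eqref{eq:decay}. So $\Pi_\eps\kappa\to\kappa$ in $L^1$ at every edge.

Applying $\Pi_\eps$ to \eqref{eq:generator} gives
\[
\Pi_\eps(\OO^v/2)=\Pi_\eps(\OO/2)-\nabla(\Delta+\eps)^{-1}\one_v+\Pi_\eps\kappa .
\]
The orientations $\OO$ and $\OO^v$ have the same law. Taking expectations here and in \eqref{eq:generator}, we get $\nabla(\Delta+\eps)^{-1}\one_v\to\EE\kappa=j_v$. Letting $\eps\to0$ in the last display then proves \eqref{eq:shift}.
\end{proof}

\begin{prop}\label{prop:haar}
The law of $\Phi$ is the Haar measure of $X_0$.
\end{prop}

\begin{proof}
Every character of $X_0$ has the form $z\mapsto\exp(2\pi i\ip az)$, where $a$ is an integer 1-chain with finite support. Suppose that its mean under the law of $\Phi$ is nonzero. By Lemma~\ref{lem:shift}, this law is invariant under translation by $j_v$. Hence $u(v):=\ip a{j_v}$ is an integer for every $v$, and $u$ has finite support by \eqref{eq:decay}.

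By Lemma~\ref{lem:shift} again, $u$ is the pointwise limit of $(\Delta+\eps)^{-1}\nabla^*a$. Thus $\Delta u=\nabla^*a$. For $\varphi\in X$, it follows that $\ip a{\nabla\varphi}=\sum_xu(x)\Delta\varphi(x)=0$ in $\TT$. So the character is trivial.
\end{proof}

\subsection{Lemmas on Two Forests with the Same Image}

Let $\mu_z$ be the conditional law of $\omega$ given $\Phi=z$. Throughout this subsection, the pair $(\omega,\omega')$ has the law
\[
\lambda:=\int_{X_0}\mu_z\otimes\mu_z\,dz .
\]
This law is symmetric and translation invariant. Our goal is to show that $\bar\omega=\bar\omega'$.

For a fixed $t\in X_0$, a \emph{$t$-move} is a coupling $(\omega,\omega_1)$ of $\mu$ with itself such that $\Phi(\omega_1)=\Phi(\omega)+t$. Viewed as a Markov kernel, it sends $\mu_z$ to $\mu_{z+t}$ for almost every $z$. Therefore \emph{applying $t$-moves independently to $\omega$ and $\omega'$ preserves $\lambda$.} The identity and the rotations $R_\theta$ are $0$-moves, and $\omega\mapsto\omega^v$ is a $(-j_v)$-move.

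The gradient $Y-Y'$ is integer valued, so we can write
\begin{equation}\label{eq:ch}
Y-Y'=\nabla h,\qquad\tfrac12(\OO-\OO')=c+\nabla h .
\end{equation}
Here $h$ is an integer function, defined up to a constant, and $c$ is an integer flow. Our first lemma is an infinite version of Theorem~\ref{thm:BBY}(2).

\begin{lemma}\label{lem:disjoint}
The chains $c$ and $\nabla h$ have disjoint supports. Both take values in $\{0,\pm1\}$, and both are compatible with $\OO$ and with $-\OO'$.
\end{lemma}

\begin{proof}
At each edge, $c$ and $\nabla h$ are integers whose sum lies in $\{0,\pm1\}$. Hence $c\,\nabla h\le0$. Lemma~\ref{lem:proj}, applied to $(\OO-\OO')/2$, shows that the sum of these products over the edges $(0,\mathbf e_i)$ has mean zero. By invariance, $c\,\nabla h=0$ everywhere. The other claims hold for $(\OO-\OO')/2$, and so they hold for its two disjoint parts.
\end{proof}

\begin{lemma}\label{lem:constant}
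The function $h$ is constant on every tree of $T$.
\end{lemma}

\begin{proof}
Fix $v$, and apply the coupling of Proposition~\ref{prop:couple2} independently to $\omega$ and $\omega'$. The new pair $(\omega^v,\omega'^v)$ has law $\lambda$. By \eqref{eq:generator} and \eqref{eq:shift}, its decomposition \eqref{eq:ch} is given by
\[
\nabla h^v=\nabla h+\kappa-\kappa',\qquad c^v=c-\rho_v+\rho'_v .
\]
By Lemma~\ref{lem:disjoint}, the flow $c^v$ is compatible with $\OO^v$ and with $-\OO'^v$. The sets in $\cA$ and $\cA'$ are finite, and their boundaries are directed cuts of $\OO^v$ and $\OO'^v$ respectively. So $c^v\kappa=c^v\kappa'=0$ by \eqref{eq:orth}. Using Lemma~\ref{lem:disjoint} for both pairs, we find that at every edge
\[
0=c^v\,\nabla h^v=c^v\,\nabla h=\rho'_v\,\nabla h-\rho_v\,\nabla h .
\]
Now $\rho_v\sim\OO$ and $\rho'_v\sim\OO'$, so $\rho_v\nabla h\ge0\ge\rho'_v\nabla h$. Both products must vanish. Thus $h$ is constant along $\rho_v$ for every $v$, and any two such paths in the same tree meet.
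\end{proof}

\begin{lemma}\label{lem:partition}
The trees of $T$ and $T'$ have the same vertex sets. The flow $c$ equals $(\OO-\OO')/2$ on inner edges and vanishes on outer edges.
\end{lemma}

\begin{proof}
The pair $(\omega,R_\theta\omega')$ has law $\lambda$. By \eqref{eq:rotate}, it has the same flow $c$, while $h$ is replaced by
\begin{equation}\label{eq:htheta}
h_\theta:=h+\one_{\{\tau'\ge\theta\}} .
\end{equation}
Apply Lemmas~\ref{lem:disjoint} and~\ref{lem:constant} to $h$ and to $h_\theta$, for all rational $\theta$. They show that $\tau'$ is constant on the trees of $T$, and that $c$ vanishes on every edge across which $\tau'$ changes. Distinct trees of $T'$ have distinct labels. So every tree of $T$ lies within the vertex set of a tree of $T'$, and the converse holds by symmetry. Hence $c$ vanishes on outer edges. On inner edges $\nabla h=0$.
\end{proof}

We now compare the two forests edge by edge. To avoid infinite sums, we first replace $\sigma$ by a signature that is governed by a chain with finite support. Proposition~\ref{prop:couple1} says that this replacement is unlikely to affect a given edge.

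\begin{lemma}\label{lem:forest}
We have $T=T'$.
\end{lemma}

\begin{proof}
Fix an edge $f$ and a finite edge set $S$ containing it. Choose a 1-chain $w$, supported on $S$, that induces $\sigma$ on the circuits contained in $S$. After a small perturbation, its values on the edges of $S$ are linearly independent over $\mathbb Q$. Then $\ip wC\ne0$ for every circuit $C$ that meets $S$. Let $\wt\sigma$ direct these circuits so that $\ip wC>0$, and let it agree with $\sigma$ on all others. This signature is acyclic: on any finite edge set it is induced by $w$ plus a small positive multiple of a chain inducing $\sigma$.

Apply the coupling of Proposition~\ref{prop:couple1} to $\omega$ and to $\omega'$. Call the results $\omega_1$ and $\omega_2$, and put $\OO_i=\OO_{\wt\sigma}(\omega_i)$. The labels are unchanged, so all four forests have the same inner edges. The flows $\OO_1-\OO$ and $\OO_2-\OO'$ vanish on outer edges. By Lemma~\ref{lem:partition}, the chain
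\[
b:=\begin{cases}(\OO_1-\OO_2)/2&\text{on inner edges,}\\0&\text{on outer edges}\end{cases}
\]
is therefore a flow. It is compatible with $\OO_1$ and with $-\OO_2$.

Write $\rho_{i,x}$ for the paths of $T_i$, and define
\[
\pi_i(x):=\ip w{\rho_{i,x}},\qquad r_i:=w-\nabla\pi_i .
\]
Only finitely many paths $\rho_{i,x}$ meet $S$, so $\pi_i$ and $r_i$ have finite support. For $e=(x,y)$ we have $r_i(e)=\ip w{e+\rho_{i,x}-\rho_{i,y}}$. By \eqref{eq:fund}, this gives three properties.
\begin{enumerate}
\item[(i)] The chain $r_i$ vanishes on $T_i$.
\item[(ii)] On inner edges, $r_i\OO_i\ge0$.
\item[(iii)] On inner edges in $S\setminus T_i$, the chain $r_i$ is nonzero.
\end{enumerate}
By \eqref{eq:orth}, the gradient $r_1-r_2=\nabla(\pi_2-\pi_1)$ is orthogonal to every flow. We use this twice.

First, $\ip{r_1-r_2}b=0$. By (ii), $r_1b\ge0\ge r_2b$ at every edge, so both products vanish. Hence $\OO_1=\OO_2$ on every inner edge where $r_1$ or $r_2$ is nonzero. It follows that $r_1\OO_2\ge0$ and $r_2\OO_1\ge0$ on inner edges.

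Second, suppose that $f\in T_2\setminus T_1$, and choose $x$ so that $\rho_{2,x}$ uses $f$. The chain $\rho_{2,x}-\rho_{1,x}$ is a flow. By (i),
\[
0=\ip{r_1-r_2}{\rho_{2,x}-\rho_{1,x}}=\ip{r_1}{\rho_{2,x}}+\ip{r_2}{\rho_{1,x}} .
\]
The path $\rho_{i,x}$ consists of inner edges and is compatible with $\OO_i$. So every term of the two sums on the right is nonnegative. By (iii), the term of $f$ in the first sum is positive, a contradiction. The case $f\in T_1\setminus T_2$ is symmetric.

We have shown that $f\notin T_1\triangle T_2$. Hence $\PP(f\in T\triangle T')\le4\delta_f(S)$, and the lemma follows by letting $S$ increase to the whole lattice.
\end{proof}

\begin{remark}
The argument in \cite[Section 5.1]{DMTY} records the sign constraints coming from two bases in a pair of fourientations, and obtains a cocircuit from the 3-painting axiom. On $\Z^d$ such a cocircuit could be infinite, and it would then not have to be orthogonal to infinite flows. Its place is taken here by $r_1-r_2$, a difference of reduced costs in the sense of linear programming, which has finite support.
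\end{remark}

For $d\le4$ we have reached our goal. In higher dimensions it remains to recover the labels.

\begin{lemma}\label{lem:order}
Let $d\ge5$. If $\tau(x)<\tau(y)$, then $h(y)-h(x)\in\{0,1\}$.
\end{lemma}

\begin{proof}
We show by induction on $m$ that, $\lambda$-almost surely, the claim holds whenever the trees of $x$ and $y$ are at distance at most $m$ in $\Z^d$. For $m=1$, some edge points from the tree of $x$ to the tree of $y$ in $\OO$. The claim then follows from Lemmas~\ref{lem:disjoint} and~\ref{lem:constant}.

Suppose that two trees $K$ and $L$ are at distance $m+1$. Let $e=x_0x_1$ be the first edge of a shortest path from $K$ to $L$. The vertex $x_1$ lies in a third tree. Let $e'$ be the last edge of $\rho_{x_1}$, and put $A=D_{e'}$. Replace $e'$ by $e$, and give the vertices of $A$ the label of $K$. In the resulting labelled forest $\omega_1$, the trees $K\cup A$ and $L$ are at distance at most $m$. The orientation can change only on edges that meet $A$, so $\OO(\omega_1)=\OO+2a$ for an integer chain $a$ with finite support.

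There are countably many possibilities for $(A,e,e',a)$. Fix one, and work on the event that it arises from $\omega$ in this way. Exchanging $e'$ for $e$ is a bijection from the spanning trees of $G_n$ that meet $\partial A$ only in $e'$ to those that meet it only in $e$. In the limit, the exchange preserves the forest measure between the two corresponding cylinder events. The labels remain independent and uniform. So, on our event, the law of $\omega_1$ is bounded above by $\mu$. By Lemma~\ref{lem:shift},
\[
Y(\omega_1)=Y+t,\qquad\text{where }t:=\lim_{\eps\downarrow0}\Pi_\eps a=\sum_v\nabla^*a(v)\,j_v .
\]

Compose finitely many of the couplings of Proposition~\ref{prop:couple2}, read forwards or backwards, to obtain a $t$-move. Apply it to $\omega'$, and call the result $\omega'_1$. By \eqref{eq:shift} and Proposition~\ref{prop:couple2}(3), we have $Y(\omega_1')=Y'+t+\nabla k$ with $k$ finitely supported. Given $\omega$, the law of $\omega_1'$ is $\mu_{\Phi(\omega_1)}$. So, on our event, the law of $(\omega_1,\omega_1')$ is bounded above by $\lambda$, and the induction hypothesis applies to this pair. Its function in \eqref{eq:ch} is $h-k$. The trees $K$ and $L$ are infinite, so each contains a vertex at which $k=0$. Since $h$ is constant on $K$ and on $L$, the claim follows for these two trees.
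\end{proof}

\subsection{Proving the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
We have seen that $\Phi$ is equivariant and that its law is Haar measure. We claim that $\bar\omega=\bar\omega'$ under $\lambda$. Lemma~\ref{lem:forest} gives $T=T'$, so we may assume that $d\ge5$.

Let $\tau(x)<\tau(y)$. Apply Lemma~\ref{lem:order} to $h$, and to the functions $h_\theta$ of \eqref{eq:htheta} for all rational $\theta$. This leaves two possibilities:
\[
h(y)=h(x)\ \text{ and }\ \tau'(x)<\tau'(y),\qquad\text{or}\qquad h(y)=h(x)+1\ \text{ and }\ \tau'(y)<\tau'(x).
\]
Thus $h$ is nondecreasing in $\tau$ and takes at most two values. The order of the trees by $\tau'$ arises from their order by $\tau$ by moving a final segment to the front. In particular, the two cyclic orders agree.

Enumerate the trees by a rule that depends only on $T$. By the law of large numbers, $\tau(y)-\tau(x)\bmod1$ is the limiting proportion of trees that lie cyclically between the tree of $x$ and the tree of $y$. The same is true for $\tau'$, and the claim follows.

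Consequently, for almost every $z$, the law of $\bar\omega$ under $\mu_z$ is a point mass. Its location depends measurably on $z$, and this is the inverse of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
By Lemma~\ref{lem:shift}, every subsequential limit of $(\omega_n,\omega_n^v)$ satisfies $\Phi(\omega^v)=\Phi(\omega)-j_v$. Since $\Phi$ is invertible, this determines the joint law of $(\bar\omega,\bar\omega^v)$. Hence
\begin{equation}\label{eq:torsor}
(\bar\omega_n,\bar\omega_n^v)\longrightarrow\big(\bar\omega,\ \Phi^{-1}(\Phi(\bar\omega)-j_v)\big)\qquad\text{in law,}
\end{equation}
which is the asserted convergence.
\end{proof}

\section{The Schmidt--Verbitskiy Map and Open Questions}\label{sec:further}

We first recall the construction in \cite{SV}. The ring $R=\Z[u_1^{\pm1},\dots,u_d^{\pm1}]$ acts on functions on $\Z^d$ by convolution. It contains $\Delta$, and $X$ is the dual group of $R/(\Delta)$. Let $I=(u_1-1,\dots,u_d-1)$. Let $\gamma$ be the Green function, which solves $\Delta\gamma=\one_0$; for $d=2$ it is given by the potential kernel. Schmidt and Verbitskiy show that $g\gamma$ is summable exactly when $g$ lies in the ideal $I_d=(\Delta)+I^3$. A bounded integer configuration $\eta$ therefore defines a homomorphism
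\[
\xi_\eta:I_d/(\Delta)\to\TT,\qquad g\mapsto\big((g\gamma)*\eta\big)(0)\bmod1 .
\]
The map $\eta\mapsto\xi_\eta$ records all of their covering maps at once, and it is the map meant in Theorem~\ref{thm:SV}. They prove that these covering maps send every measure $\nu$ of maximal entropy on the recurrent sandpiles to the Haar measure of $X$. In particular, the law of $\xi_\eta$ has entropy at least $\mathsf h_d$. We need no other property of sandpiles.

\begin{proof}[Proof of Theorem~\ref{thm:SV}]
Let $q=(u_1-1)(u_2-1)$ and $J=I_d+(q)$. The functional $\sum_x g_xu^x\mapsto\sum_x g_xx_1x_2$ vanishes on $I_d$ and equals $1$ at $q$. Since $Iq\subseteq I^3$, it follows that $J=I_d\oplus\Z q$ as a group.

For $g\in I^2$, the Fourier multipliers of $g(\Delta+\eps)^{-1}$ are uniformly bounded, vanish at the origin, and converge pointwise as $\eps\to0$. By the spectral theorem,
\[
Z_g:=\lim_{\eps\downarrow0}\big(g(\Delta+\eps)^{-1}\eta\big)(0)
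\]
exists in $L^2(\nu)$. If $g\in I^3$, then the limiting multiplier is continuous, and it is the Fourier transform of $g\gamma$. In that case $Z_g=\xi_\eta(g)$ modulo $1$.

Extend $\xi_\eta$ to $J/(\Delta)$ by sending $q$ to $Z_q\bmod1$. On the ideal $(q)+I^3$, the extension is given by $g\mapsto Z_g$. So we obtain an equivariant map into the dual group $X'$ of $J/(\Delta)$.

The group $X'$ is a quotient of $X$, which is Bernoulli \cite{RS}. Hence $X'$ has completely positive entropy, and its entropy is at most $\mathsf h_d$. For an algebraic $\Z^d$-action with finite and completely positive entropy, Haar measure is the unique measure of maximal entropy \cite{LSW}. The image of $\nu$ in $X'$ has entropy at least $\mathsf h_d$, because it factors onto the law of $\xi_\eta$. It is therefore Haar measure.

Restriction from $J/(\Delta)$ to $I_d/(\Delta)$ is a homomorphism on $X'$ whose kernel is the dual of $\Z q$, a circle. So, given $\xi_\eta$, the variable $Z_q\bmod1$ is uniform on $\TT$. It is a function of $\eta$, and hence the conditional law of $\eta$ has no atoms.
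\end{proof}

We close with two questions. The inverse of $\Phi$ was obtained from a disintegration, so its regularity is unknown.

\begin{question}
How well do the values of $\Phi$ within distance $n$ of an edge predict whether that edge lies in $T$?
\end{question}

For $d\ge5$, we divided by a circle on both sides: by rotations of the labels, and by constant harmonic functions. Formula \eqref{eq:rotate} suggests that these two circles correspond.

\begin{question}
For $d\ge5$, does $\Phi$ lift to an equivariant isomorphism from the labelled forest $\omega$ to $X$ itself?
\end{question}

\end{document}
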